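\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,bm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{algo}{Algorithm}
\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\R}{\mathbb R}
\newcommand{\Sy}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\A}{\mathscr A}
\newcommand{\J}{\mathscr J}
\newcommand{\K}{\mathscr K}
\newcommand{\Lo}{\mathscr L}
\newcommand{\Q}{\mathscr Q}
\newcommand{\ii}{{\bm i}}
\newcommand{\bu}{\bm u}
\newcommand{\bx}{\bm x}
\newcommand{\bz}{\bm z}
\newcommand{\bc}{\bm c}
\newcommand{\be}{\bm e}
\newcommand{\X}{\bm X}
\newcommand{\Y}{\bm Y}
\newcommand{\bphi}{\bm\phi}
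\newcommand{\av}{\mathrm{av}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}

\title{Provable Noisy Tensor Completion Below the $n^{d/2}$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the completion of an order-$d$ tensor of side $n$ and multilinear rank $(r,\ldots,r)$ from uniformly sampled entries with Gaussian noise of variance $\sigma^2$. Published polynomial-time methods need about $n^{d/2}$ entries, and this is widely believed to be necessary. We show that for random tensors the barrier appears only above a critical noise level. For entries of unit variance, this level is $\sigma_*^2=(1+(\log n)/r)^{d-1}$. Below it, a polynomial-time algorithm attains the parametric error rate from $n^{1+O((\sigma/\sigma_*)^{2/d})}\,\mathrm{poly}(r,\log n)$ entries. Thus $n^{1+o(1)}$ entries suffice at every constant noise level when $r=o(\log n)$, and $n^{1+\varepsilon}$ suffice at a small constant noise level even when the rank is a small power of $n$. When $\sigma/\sigma_*\to\infty$, we prove that $n^{d/2-o(1)}$ entries are necessary, assuming the hardness of sparse noisy parities. The upper bound follows from a guarantee for deterministic tensors.
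\end{abstract}

\section{Introduction}
Multiway data in recommendation, imaging and signal processing are usually incomplete and inexact. Let $\T\in\R^{n\times\cdots\times n}$ be an unknown tensor of fixed order $d\ge3$ and multilinear rank $(r,\ldots,r)$. In noisy tensor completion we are given $m$ independent samples $(\ii,y)$, where
\begin{equation}\label{eq:model}
\ii\text{ is uniform on }[n]^d,\qquad y=\T_\ii+\xi,\qquad \xi\sim N(0,\sigma^2)\text{ is independent of }\ii,
\end{equation}
and we must estimate $\T$. The number of free parameters is
$$N=r^d+dr(n-r),$$
which is linear in $n$.

For matrices, efficient algorithms work with a sample size nearly linear in $n$ \cite{CR,KMO}. Cai, Miao, Wang and Xian \cite{CMWX} set the same goal for tensors. They stated a bound of $O(nr^2+r^{d+1})$ for noiseless dense subgaussian measurements, and left noise and entry sampling as open directions.\footnote{We do not use their theorem. Its initialization estimate assumes that the truncated HOSVD is unchanged by a projection in all modes, but projecting the other modes can change the singular vectors of a matricization. Luo and Zhang \cite{LZ} give low-degree evidence that efficient regression with dense Gaussian measurements needs about $n^{d/2}$ samples.} Work on tensor completion falls into three groups.
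\begin{itemize}
\item \emph{Inefficient methods.} For bounded rank, nearly linearly many entries determine the tensor, both exactly \cite{HT} and under noise \cite{GPY}. These results do not give polynomial-time algorithms.
\item \emph{Efficient methods.} Sum-of-squares, spectral and gradient methods use at least about $n^{d/2}$ entries \cite{BM,MS,XY,XYZ,CLPC,SZ}. Barak and Moitra \cite{BM} related this exponent to the refutation of random constraint satisfaction problems. It has since been regarded as the computational limit of the noisy problem; see the discussion in \cite{LMSZ}.
\item \emph{Modified problems.} Nearly linear sample sizes are possible with side information \cite{YX} or non-uniform sampling \cite{LMSZ}. For noiseless tensors of rank one, completion reduces to linear systems \cite{SZ,GL}.
\end{itemize}

We treat the unmodified problem \eqref{eq:model}. Our benchmark is the \emph{random Tucker model}: the factor matrices have independent $N(0,1)$ entries, and the core is independent of them and uniform on the unit sphere. The mode subspaces are then uniformly random, as in the random orthogonal model of \cite{CR}, and every entry of $\T$ has variance one. Define
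\begin{equation}\label{eq:crit}
\sigma_*=\Big(1+\frac{\log n}{r}\Big)^{(d-1)/2}.
\end{equation}
We prove that for every rank $r=n^{o(1)}$, the number of entries needed in polynomial time is
$$
\text{at most }n^{1+o(1)}\ \text{ if }\sigma/\sigma_*\to0,\qquad\quad
\text{at least }n^{d/2-o(1)}\ \text{ if }\sigma/\sigma_*\to\infty .
$$
The upper bound is unconditional, depends polynomially on $r$, and comes with root mean square error $O(\sigma\sqrt{N/m})$. The lower bound assumes that sparse noisy parities are hard. Table \ref{tab} compares the upper bound with earlier ones.

\begin{table}[ht]
\centering
\begin{tabular}{cccc}
\hline\hline
 & Sampling Scheme & Noise & Sampling Complexity\\
\hline
this paper & Uniform & $\sigma=o(\sigma_*)$ & $n^{1+o(1)}\,\mathrm{poly}(r)$\\
\cite{XY} & Uniform & No & $n^{3/2}\,\mathrm{poly}(r,\log n)$\\
\cite{BM,XYZ,CLPC} & Uniform & Yes & $n^{3/2}\,\mathrm{poly}(r,\log n)$\\
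\cite{YX} & Uniform, with side information & Yes & $n^{1+\varepsilon}$ (fixed rank)\\
\cite{LMSZ} & Wedge sampling & Yes & $n\,\mathrm{poly}(\log n)$ (fixed rank)\\
\hline
\end{tabular}
\caption{Polynomial-time completion of order-$3$ tensors. The assumptions on $\T$ differ between rows. The first row is for the random Tucker model; Theorem \ref{thm:main} covers deterministic tensors.}
\label{tab}
\end{table}

The algorithm rests on two observations.
\begin{itemize}
\item \emph{The squared entries determine everything except one sign per slice.} Averaging $\T$ over $d-2$ modes destroys the signal, but averaging its entrywise square does not. A spectral method therefore finds an unknown linear image of $\bu\bu^T$ for each row $\bu$ of each factor matrix. We undo this quadratic embedding with a loss that is polynomial in $r$.
\item \emph{A small fraction of large entries determines the signs.} An entry that exceeds the largest noise value gives an error-free linear equation over $\mathbb F_2$. Gaussian elimination finds the signs on a sub-block, and two rounds of voting extend them to all slices. The level $\sigma_*$ is where such entries cease to exist.
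\end{itemize}
Several ingredients have precedents. Collapsing a tensor to a matrix by averaging is used in \cite{YX}. Transforming responses nonlinearly before a spectral step is used for polynomial regression in \cite{CM}. Signs are found over $\mathbb F_2$ in the rank-one results \cite{SZ,GL}, and elimination on the most reliable equations is the idea of ordered statistics decoding \cite{FL}. The final local iteration uses the tangent space decomposition of \cite{KL,KSV}, as does \cite{CMWX}.

Section \ref{sec:pre} fixes notation and Section \ref{sec:alg} describes the algorithm. Section \ref{sec:res} states the results, Section \ref{sec:proofs} proves them, and Section \ref{sec:con} lists what remains open.

\section{Notations and Tensor Preliminaries}\label{sec:pre}
We use calligraphic letters for tensors, bold letters for matrices and vectors, and script letters for linear operators. The $j$-th largest singular value is $s_j(\cdot)$, and $\|\cdot\|$ is the Euclidean or operator norm. Standard basis vectors are $\be_j$, and $\sign(0)=1$. The letters $C,c,C_0,C_1$ denote positive constants that depend only on $d$. Running times count real arithmetic operations, with square roots and SVDs as primitives.

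\subsection{Tensor Operations}
The mode-$k$ matricization of $\mathcal B$ is $\mathcal B_{(k)}$, and $\times_k$ is the mode-$k$ product. We write $\mathcal B(\bz_1,\ldots,\bz_d)=\langle\mathcal B,\bz_1\otimes\cdots\otimes\bz_d\rangle$. For a tensor $\mathcal X$ of side $n$, let $\|\mathcal X\|_\av=n^{-d/2}\|\mathcal X\|_F$. The symmetric product is $\bm a\odot\bm b=(\bm a\otimes\bm b+\bm b\otimes\bm a)/2$, and its norm is at least $\|\bm a\|\|\bm b\|/\sqrt2$.

Let $\Sy$ be the space of symmetric $r\times r$ matrices with the Frobenius inner product. Its dimension is $R=r(r+1)/2$. Let $\mathbb W\subset\Sy\otimes\Sy$ be the space of fully symmetric tensors of order four. Its dimension is $\binom{r+3}4$.

\subsection{Multilinear Rank and Tangent Spaces}
A tensor of multilinear rank $(r,\ldots,r)$ has a Tucker decomposition $\T=\C\times_{k\in[d]}\bm U^{(k)}$ with $\bm U^{(k)}\in\R^{n\times r}$. We do not require orthonormal factors. If $\bu^{(k)}_j\in\R^r$ is the $j$-th row of $\bm U^{(k)}$, then
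$$\T_\ii=\C\big(\bu^{(1)}_{i_1},\ldots,\bu^{(d)}_{i_d}\big).$$
For a parameter $\theta=(\mathcal B,\X^{(1)},\ldots,\X^{(d)})$, put
$$F(\theta)=\mathcal B\times_{k\in[d]}\X^{(k)},\qquad \|\theta\|^2=\|\mathcal B\|_F^2+\frac1n\sum_k\|\X^{(k)}\|_F^2,$$
and let $\|\theta\|_\infty$ be its largest coordinate in absolute value. The derivative of $F$ at $\theta_0=(\mathcal B_0,\X_0^{(1)},\ldots,\X_0^{(d)})$ is
\begin{equation}\label{eq:J}
\J\dot\theta=\dot{\mathcal B}\times_{k\in[d]}\X_0^{(k)}+\sum_{k=1}^d\mathcal B_0\times_{k'\ne k}\X_0^{(k')}\times_k\dot\X^{(k)} .
\end{equation}
Let $\mathbb G=\{\dot\theta:(\X_0^{(k)})^T\dot\X^{(k)}=\bm0\text{ for all }k\}$. For $\dot\theta\in\mathbb G$, the $d+1$ summands in \eqref{eq:J} are mutually orthogonal. If the $\X_0^{(k)}$ have rank $r$, then $\dim\mathbb G=N$.

\section{Algorithms}\label{sec:alg}
The inputs are the samples, $r$, $\sigma$, and a conditioning bound $\Lambda$ defined in Section \ref{sec:reg}. Put
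$$\eta=\sqrt{n\log n/m},\qquad \nu=2\sigma\sqrt{d\log n}.$$
Split the samples into seven batches of size $m'=\lfloor m/7\rfloor$. We write $\hE_b[\,\cdot\,]$ for the average over the samples $(\ii,y)$ in batch $b$. Mode indices are read modulo $d$. If some step is undefined, the output is zero.

\subsection{Recovery up to Signs}
The first stage sees the data only through $y^2-\sigma^2$, an unbiased estimate of $\T_\ii^2$.

\begin{algo}[Unsigned model]\label{alg:1}
Perform Steps 1--5 for each mode $k$, and then Steps 6--7.
\begin{enumerate}
\item Let $\hat{\bm V}\in\R^{n\times R}$ hold the top $R$ right singular vectors of $\hE_1[n(y^2-\sigma^2)\be_{i_k}\be_{i_{k+1}}^T]$. Let $\bm b_j$ be the $j$-th row of $\sqrt n\hat{\bm V}$, projected onto the ball of radius $\Lambda^{2d+3}$.
\item For $j\in[n]$, set $\hat\bphi_j=\hE_2[n\bm1\{i_k=j\}(y^2-\sigma^2)\bm b_{i_{k+1}}]\in\R^R$.
\item Let $\hat\Q$ be the projector onto the orthogonal complement of the top $\binom{r+3}4$ eigenvectors of $\frac1n\sum_j(\hat\bphi_j\otimes\hat\bphi_j)(\hat\bphi_j\otimes\hat\bphi_j)^T$. Let $o\in[n]$ maximize $\|\hat\bphi_o\|$, and set $\hat\rho_j=\|\hat\Q(\hat\bphi_j\odot\hat\bphi_o)\|$.
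\item If $\hat\rho_j<\eta^{1/4}$, set $\hat\bz_j=(\|\hat\bphi_j\|/\|\hat\bphi_o\|)^{1/2}\hat\bphi_o$. Otherwise let $\hat{\bm\zeta}$ be a unit vector minimizing $\|\hat\Q(\hat{\bm\zeta}\odot\hat\bphi_o)\|^2+\|\hat\Q(\hat{\bm\zeta}\odot\hat\bphi_j)\|^2$, and set
$$\hat\bz_j=\bigg(\frac{\hat\rho_j}{2\|\hat\Q(\hat{\bm\zeta}\otimes\hat{\bm\zeta})\|}\bigg)^{1/2}\hat{\bm\zeta}.$$
\item Let $\hat{\bm E}\in\R^{R\times r}$ hold the top $r$ eigenvectors of $\frac1n\sum_j\hat\bz_j\hat\bz_j^T$. Set $\hat\bx^{(k)}_j=\hat{\bm E}^T\hat\bz_j$.
\item Put $\hat\Y^{(k)}_j=\hat\bx_j^{(k)}(\hat\bx_j^{(k)})^T$, and define $\hat\Gamma_k:\Sy\to\Sy$ by $\hat\Gamma_k\X=\frac1n\sum_j\langle\X,\hat\Y_j^{(k)}\rangle\hat\Y_j^{(k)}$. Set
$$\hat{\mathcal P}=\Big(\bigotimes_k\hat\Gamma_k^{-1}\Big)\hE_3\Big[(y^2-\sigma^2)\bigotimes_k\hat\Y^{(k)}_{i_k}\Big],\qquad
\hat P(\bz_1,\ldots,\bz_d)=\Big\langle\hat{\mathcal P},\bigotimes_k\bz_k\bz_k^T\Big\rangle .$$
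\item Let $\bm a\in[r]^d$ maximize $\hat P(\be_{a_1},\ldots,\be_{a_d})$. For $\bm h\in[r]^d$, set
$$\hat\D_{\bm h}=\partial_{t_1}\cdots\partial_{t_d}\sqrt{\hat P(\be_{a_1}+t_1\be_{h_1},\ldots,\be_{a_d}+t_d\be_{h_d})}\ \Big|_{t=0}.$$
Output the tensor with entries $\tilde\T_\ii=\hat\D(\hat\bx^{(1)}_{i_1},\ldots,\hat\bx^{(d)}_{i_d})$.
\end{enumerate}
\end{algo}

\subsection{Recovery of the Signs}
We will see that $\tilde\T_\ii\approx\epsilon_\ii\T_\ii$, where $\epsilon_\ii=\prod_k\epsilon^{(k)}_{i_k}$ for $dn$ unknown signs $\epsilon^{(k)}_j$. Let $\chi_{k,j}$ be the standard basis of $\mathbb F_2^{dn}$, and put $\chi_\ii=\sum_k\chi_{k,i_k}$.

\begin{algo}[Elimination and voting]\label{alg:2}\leavevmode
\begin{enumerate}
\item Let $\mathbb H=\{\ii:|\tilde\T_\ii|\ge\nu+1/(2\Lambda)\}$. By Gaussian elimination over $\mathbb F_2$, find signs $\hat\epsilon^{(k)}_j$ such that $\prod_k\hat\epsilon^{(k)}_{i_k}=\sign(y\tilde\T_\ii)$ for every sample of batch 4 with $\ii\in\mathbb H$.
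\item Let $\mathbb V$ be the span of the vectors $\chi_\ii$ of these samples, and let $\mathbb H'=\{\ii\in\mathbb H:\chi_\ii\in\mathbb V\}$. Call $j$ and $j'$ equivalent in mode $k$ if $\chi_{k,j}+\chi_{k,j'}\in\mathbb V$. Choose one class $I_k$ in each mode so as to maximize $|\mathbb H'\cap(I_1\times\cdots\times I_d)|$.
\item Set $w^{(k,0)}_j=\hat\epsilon^{(k)}_j\bm1\{j\in I_k\}$. For $l=0,1$, set
$$w^{(k,l+1)}_j=\hE_{5+l}\Big[n\bm1\{i_k=j\}\,y\,\tilde\T_\ii\prod_{k'\ne k}w^{(k',l)}_{i_{k'}}\Big].$$
\item Output $\theta_0=(\hat\D,\X_0^{(1)},\ldots,\X_0^{(d)})$, where $\X_0^{(k)}$ has rows $\sign(w^{(k,2)}_j)\,\hat\bx^{(k)}_j$.
\end{enumerate}
\end{algo}

\subsection{Local Refinement}
Let $\A\mathcal X$ be the vector of entries of $\mathcal X$ at the locations of batch 7, divided by $\sqrt{m'}$. Let $\bm y=\A\T+\bm\xi$ be the observations of that batch, scaled in the same way. Take $\J$ and $\mathbb G$ at $\theta_0$, and let $\mathbb B=\{\theta:\|\theta-\theta_0\|_\infty\le\eta^{1/64}\}$.

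\begin{algo}[Gauss--Newton iteration with a fixed tangent space]\label{alg:3}
For $l=0,1,\ldots$, compute
$$\bar\theta_l=\underset{\theta\in\theta_0+\mathbb G}{\mathrm{argmin}}\ \big\|\A\big(F(\theta_l)+\J(\theta-\theta_l)\big)-\bm y\big\|,\qquad \T_l=F(\theta_l)+\J(\bar\theta_l-\theta_l),$$
and let $\theta_{l+1}$ be the coordinatewise projection of $\bar\theta_l$ onto $\mathbb B$.
\end{algo}

For fixed $d$ and $m\le n^d$, computing $\T_l$ takes time polynomial in $n$ and $l$, whatever the rank.

\section{Recovery Guarantee}\label{sec:res}
\subsection{Regular Tensors}\label{sec:reg}
For each mode $k$, define $\bm M^{(k)}\in\R^{n\times n}$ by
$$[\bm M^{(k)}]_{jj'}=n^{1-d}\sum_{\ii:\ i_k=j,\ i_{k+1}=j'}\T_\ii^2 .$$
This matrix has rank at most $R$; see \eqref{eq:M} below.

\begin{defn}
Let $\Lambda\ge\max\{2,r\}$. The tensor $\T$ is \emph{$\Lambda$-regular at noise level $\sigma$} if it has a Tucker decomposition such that, for every mode $k$:
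\begin{itemize}
\item[(R1)] $\|\C\|_F\le\Lambda$, and $\|\bu^{(k)}_j\|\le\Lambda$ for all $j$;
\item[(R2)] $\frac1n\sum_j\langle\mathcal F,(\bu_j^{(k)})^{\otimes4}\rangle^2\ge\|\mathcal F\|_F^2/\Lambda$ for all $\mathcal F\in\mathbb W$;
\item[(R3)] $s_R(\bm M^{(k)})\ge1/\Lambda$;
\item[(R4)] at least $n^d/\Lambda$ entries satisfy $|\T_\ii|\ge\nu+1/\Lambda$.
\end{itemize}
\end{defn}

All four conditions weaken as $\Lambda$ grows. Condition (R1) plays the role of incoherence. Condition (R2) keeps the rows away from every quartic cone, and (R3) is a condition number bound for the squared tensor. Only (R4) involves the noise, and it allows most entries to be buried in it. The first three conditions hold after a small random perturbation of any bounded core and factors.

\begin{prop}\label{prop:smooth}
Let $K\ge\max\{2,r\}$ and $n\ge K^C$. Suppose the entries of $\C,\bm U^{(1)},\ldots,\bm U^{(d)}$ are independent, lie in $[-K,K]$, and have densities bounded by $K$. Then (R1)--(R3) hold with $\Lambda=K^C$, with probability at least $1-C/K$.
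\end{prop}

\subsection{Main Results and Sampling Complexity}
\begin{theorem}[Recovery guarantee]\label{thm:main}
Let $\T$ be $\Lambda$-regular at noise level $\sigma\ge0$, and let $\Lambda^{C_0}n\log n\le m\le n^d$. With probability at least $1-1/n$, the tensors produced by Algorithms \ref{alg:1}--\ref{alg:3} satisfy
\begin{equation}\label{eq:err}
\|\T_l-\T\|_\av\le12\,\sigma\sqrt{N/m}+2^{-l}\qquad\text{for all }l\ge0 .
\end{equation}
\end{theorem}

The first term is the parametric rate for $N$ unknowns, with no logarithmic factor and no dependence on $\Lambda$.

\begin{theorem}[Sampling complexity below $\sigma_*$]\label{thm:random}
Let $\T$ follow the random Tucker model, let $0\le\sigma\le\sigma_*$, and suppose that
\begin{equation}\label{eq:m}
n^{1+C_1(\sigma/\sigma_*)^{2/d}}(r\log n)^{C_1}\le m\le n^d .
\end{equation}
Run the algorithms with $\Lambda=n^{C(\sigma/\sigma_*)^{2/d}}(r\log n)^C$. Then \eqref{eq:err} holds with probability at least $1-C/\log n$.
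\end{theorem}

For fixed $r$ and any fixed $\sigma$, the requirement is $m\ge n\exp(O((\log n)^{1/d}))$. Since $\sigma_*\ge1$, for every $\varepsilon>0$ there is also an $\alpha>0$ such that $n^{1+\varepsilon}$ entries suffice whenever $r\le n^\alpha$, $\sigma\le\alpha$ and $n$ is large.

The lower bound uses the sparse learning-parity-with-noise assumption, which goes back to \cite{Fei,Ale,ABW}.

\begin{conj}[Noisy $d$-XOR]\label{conj}
For every $\gamma>0$ there is a $\delta>0$ with the following property. Draw uniform signs $\epsilon_j^{(k)}$ and $\lfloor n^{d/2-\gamma}\rfloor$ independent uniform indices $\ii\in[n]^d$. In the planted case, label each index by $\epsilon_\ii$, flipped independently with probability $n^{-\delta}$. In the null case, use independent uniform labels. Then every polynomial-time test distinguishes the two cases with advantage $o(1)$.
\end{conj}

This $d$-partite form follows from the usual one by splitting the variables into $d$ groups and keeping the constant fraction of equations that meet every group.

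\begin{theorem}[Hardness above $\sigma_*$]\label{thm:hard}
Assume Conjecture \ref{conj}. For every $\gamma>0$ there is an $A$ such that the following holds. Let $r\le n$, $\sigma\ge A\sigma_*$ and $m\le n^{d/2-\gamma}$ be efficiently computable functions of $n$, and let $\T$ follow the random Tucker model. Then every polynomial-time estimator $\hat\T\ne0$ satisfies
$$\frac{\langle\hat\T,\T\rangle}{\|\hat\T\|_F\|\T\|_F}\to0\quad\text{in probability.}$$
\end{theorem}

Noisy completion was linked to noisy linear equations in \cite{BM,BBTV}. Theorem \ref{thm:hard} makes this link for the same distribution as Theorem \ref{thm:random} and at a matching noise level.

\section{Proofs}\label{sec:proofs}
Section \ref{sec:key} analyzes Algorithms \ref{alg:1} and \ref{alg:2}. The later subsections prove the four results in turn.

\subsection{Key Lemmas}\label{sec:key}
Assume the hypotheses of Theorem \ref{thm:main}. We write $a\lesssim b$ if $a\le\Lambda^Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$. The symbol $O^*(b)$ denotes an object of norm $\lesssim b$. Since $\Lambda\ge\max\{2,r\}$, this notation absorbs constants and fixed powers of $r$. The hidden exponents never depend on $C_0$. As $\eta\le\Lambda^{-C_0/2}$, taking $C_0$ large makes each $O^*(\eta^c)$ below smaller than any prescribed power of $1/\Lambda$. It also forces $n$ to be large and $\Lambda\le n$.

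We use Wedin's theorem \cite{Wed} in the following form. If $\bm A$ has rank $p$ and $\|\hat{\bm A}-\bm A\|\le s_p(\bm A)/2$, then the projectors onto the top $p$ right singular subspaces differ by at most $C\|\hat{\bm A}-\bm A\|/s_p(\bm A)$.

With probability at least $1-2mn^{-2d}\ge1-2n^{-d}$, every noise value satisfies $|\xi|\le\nu$. We condition on this event. The samples remain independent and identically distributed, and the noise is symmetric with variance $\sigma^2(1-O(n^{-d}))$. By (R1) and (R4), $|\T_\ii|\le\Lambda^{d+1}$ and $\sigma\le\nu\le\Lambda^{d+1}$. Since $n^{-d}\le\eta$,
\begin{equation}\label{eq:mom}
|y|\lesssim1,\qquad \E[y\mid\ii]=\T_\ii,\qquad \E[y^2-\sigma^2\mid\ii]=\T_\ii^2+O^*(\eta).
\end{equation}

\begin{lemma}\label{lem:conc}
Let $\bm Z(\ii,y)$ be a matrix with sides at most $n^{2d}$, given by a function that may depend on the batches before batch $b$. Condition on those batches, and suppose that $\|\bm Z\|$, $\|\E\bm Z\bm Z^T\|$ and $\|\E\bm Z^T\bm Z\|$ are all $\lesssim n$. Then $\hE_b[\bm Z]=\E\bm Z+O^*(\eta)$ with probability at least $1-n^{-4}$. In particular, this applies to $\bm Z=\bm f$ and to $\bm Z=n\bm1\{i_k=j\}\bm f$ whenever $\|\bm f(\ii,y)\|\lesssim1$.
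\end{lemma}
\begin{proof}
Suppose $\|\bm Z\|\le L$ and both second moments have norm at most $v$. By the matrix Bernstein inequality \cite{Tro}, the deviation is at most $C(\sqrt{vh/m'}+Lh/m')$ except with probability $2n^{2d}e^{-h}$. Take $h=(2d+5)\log n$.
\end{proof}

We apply Lemma \ref{lem:conc} $O(n)$ times, and assume from now on that every application succeeds.

Define $\Phi_k:\Sy\to\R^n$ by $[\Phi_k\X]_j=n^{-1/2}(\bu^{(k)}_j)^T\X\bu_j^{(k)}$. We describe $\bm M^{(1)}$; the other modes are identical. View $\C$ as a vector $\bc\in\R^r\otimes\R^r\otimes\R^q$ with $q=r^{d-2}$. Define $\K:\Sy\to\Sy$ by
\begin{equation}\label{eq:K}
\langle\K\X,\Y\rangle=\langle\bc,(\X\otimes\Y\otimes\bm\Sigma)\bc\rangle,\qquad\bm\Sigma=\bigotimes_{k\ge3}\frac1n(\bm U^{(k)})^T\bm U^{(k)} .
\end{equation}
Summing $\T_\ii^2$ over $i_3,\ldots,i_d$ gives
\begin{equation}\label{eq:M}
\bm M^{(1)}=\Phi_1\K^*\Phi_2^* .
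\end{equation}

\begin{lemma}\label{lem:cond}
All singular values of $\Phi_k$, $\K$, $n^{-1/2}\bm U^{(k)}$ and $\C_{(k)}$ are $\asymp1$.
\end{lemma}
\begin{proof}
The upper bounds follow from (R1). Then \eqref{eq:M} and (R3) give the lower bounds for $\Phi_k$ and $\K$. For a unit vector $\bz$, we have $\frac1n\|\bm U^{(k)}\bz\|^2\ge\Lambda^{-2}\|\Phi_k(\bz\bz^T)\|^2$ and $\|\K(\bz\bz^T)\|_F\le\|\bm\Sigma\|\,\|\bz^T\C_{(1)}\|^2$. These give the other two lower bounds.
\end{proof}

The next two lemmas concern a single mode. We take $k=1$ and write $\bu_j=\bu_j^{(1)}$.

\begin{lemma}\label{lem:feat}
There is a linear map $\Lo:\Sy\to\R^R$ with $\|\Lo\|,\|\Lo^{-1}\|\lesssim1$ such that the vectors $\bphi_j=\Lo(\bu_j\bu_j^T)$ satisfy $\hat\bphi_j=\bphi_j+O^*(\eta)$ for all $j$.
\end{lemma}
\begin{proof}
The matrix $n(y^2-\sigma^2)\be_{i_1}\be_{i_2}^T$ meets the hypotheses of Lemma \ref{lem:conc}. By \eqref{eq:mom}, its batch average is $\bm M^{(1)}+O^*(\eta)$. By (R3) and Wedin's theorem, the row space of $\bm M^{(1)}$ has an orthonormal basis $\bm V$ with $\|\hat{\bm V}-\bm V\|_F\lesssim\eta$. This row space is the range of $\Phi_2$.

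Each column of $\bm M^{(1)}$ has norm at most $\Lambda^{2d+2}/\sqrt n$, so each row of $\sqrt n\bm V$ has norm at most $\Lambda^{2d+3}$. The projection in Step 1 therefore does not increase the error. Thus the matrix $\bm B$ with rows $\bm b_j$ satisfies $\|n^{-1/2}\bm B-\bm V\|_F\lesssim\eta$.

Put $\Lo=n^{-1/2}\bm B^T\Phi_2\K=\bm V^T\Phi_2\K+O^*(\eta)$. Its singular values are $\asymp1$ by Lemma \ref{lem:cond}. Finally, Lemma \ref{lem:conc} gives $\hat\bphi_j=\sum_{j'}[\bm M^{(1)}]_{jj'}\bm b_{j'}+O^*(\eta)$, and this sum equals $\Lo(\bu_j\bu_j^T)$.
\end{proof}

The map $\Lo$ is unknown. The next lemma removes it by using the fact that the tangent spaces to the cone $\{\bu\bu^T\}$ at two independent vectors $\bm a$ and $\bm b$ meet in the line through $\bm a\odot\bm b$.

\begin{lemma}\label{lem:root}
There are a matrix $\bm G\in\R^{r\times r}$ with $\|\bm G\|,\|\bm G^{-1}\|\lesssim1$ and signs $\epsilon_j$ such that $\hat\bx_j=\epsilon_j\bm G\bu_j+O^*(\eta^{1/16})$ for all $j$.
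\end{lemma}
\begin{proof}
\emph{Two identities.} Let $\bm a\ne\bm0$, let $\bm P$ be the projector onto $\bm a^\perp$, and let $\X\in\Sy$. Then
\begin{gather}
\dist(\X\odot\bm a\bm a^T,\mathbb W)=3^{-1/2}\|\bm a\|^2\|\bm P\X\bm P\|_F,\label{eq:id1}\\
\bm a\bm a^T\odot\bm b\bm b^T+2(\bm a\odot\bm b)\otimes(\bm a\odot\bm b)\in\mathbb W\quad\text{for all }\bm b .\label{eq:id2}
\end{gather}
The coefficient of $t^2$ in $(\bm a+t\bm b)^{\otimes4}$ gives \eqref{eq:id2}. The coefficient of $t$ shows that $(\bm a\odot\bm b)\odot\bm a\bm a^T\in\mathbb W$, so in \eqref{eq:id1} we may assume $\X=\bm P\X\bm P$. The six rearrangements of $\X\otimes\bm a\bm a^T$ are then mutually orthogonal. The tensor $\X\odot\bm a\bm a^T$ is the mean of two of them, and its projection onto $\mathbb W$ is the mean of all six. The squared distance is therefore $(\frac12-\frac16)\|\bm a\|^4\|\X\|_F^2$.

\emph{The projector.} Let $\Q$ be the projector onto the orthogonal complement of $(\Lo\otimes\Lo)\mathbb W$. By (R2), the matrix $\frac1n\sum_j(\bphi_j\otimes\bphi_j)(\bphi_j\otimes\bphi_j)^T$ has range $(\Lo\otimes\Lo)\mathbb W$, and its nonzero eigenvalues are $\gtrsim1$. Hence $\hat\Q=\Q+O^*(\eta)$. Moreover,
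$$\|\Q(\Lo\otimes\Lo)\mathcal Y\|\asymp\dist(\mathcal Y,\mathbb W)\qquad\text{for all }\mathcal Y\in\Sy\otimes\Sy .$$
Since $\|\bphi_j\|\asymp\|\bu_j\|^2$, Lemma \ref{lem:cond} gives $\|\bu_o\|\asymp1$. Define $\rho_j=\|\Q(\bphi_j\odot\bphi_o)\|$ and $\bz_j=\Lo(\bu_o\odot\bu_j)$. Then $\hat\rho_j=\rho_j+O^*(\eta)$, and \eqref{eq:id1} and \eqref{eq:id2} give
\begin{equation}\label{eq:rho}
\rho_j\asymp\dist(\bu_j,\R\bu_o)^2,\qquad \rho_j=2\|\Q(\bz_j\otimes\bz_j)\| .
\end{equation}
We claim that $\hat\bz_j=\pm\bz_j+O^*(\eta^{1/16})$ for every $j$.

\emph{Case $\hat\rho_j<\eta^{1/4}$.} By \eqref{eq:rho}, $\bu_j=t\bu_o+O^*(\eta^{1/8})$ with $|t|\lesssim1$. So $\bz_j=t\bphi_o+O^*(\eta^{1/8})$ and $\|\hat\bphi_j\|/\|\hat\bphi_o\|=t^2+O^*(\eta^{1/8})$. Taking the square root proves the claim.

\emph{Case $\hat\rho_j\ge\eta^{1/4}$.} Now $\rho_j\ge\eta^{1/4}/2$, so $\bu_o$ and $\bu_j$ are independent. Let $\bm H$ be the $r\times r$ matrix whose columns are $\bu_o$, $\bu_j$ and an orthonormal basis of their orthogonal complement. Then $\|\bm H\|\lesssim1$ and $\|\bm H^{-1}\|\lesssim\rho_j^{-1/2}$. Write $\X=\bm H\X'\bm H^T$. Since $\bm H^{\otimes4}$ preserves $\mathbb W$,
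\begin{align*}
\dist(\X\odot\bu_o\bu_o^T,\mathbb W)&\gtrsim\rho_j^2\dist(\X'\odot\be_1\be_1^T,\mathbb W),\\
\dist(\X\odot\bu_j\bu_j^T,\mathbb W)&\gtrsim\rho_j^2\dist(\X'\odot\be_2\be_2^T,\mathbb W).
\end{align*}
By \eqref{eq:id1}, the two distances on the right control all entries of $\X'$ except $X'_{12}=X'_{21}$. Hence the map
$$\bz\mapsto\big(\Q(\bz\odot\bphi_o),\ \Q(\bz\odot\bphi_j)\big)$$
has kernel $\R\bz_j$, and its other singular values are $\gtrsim\rho_j^2\gtrsim\eta^{1/2}$. Wedin's theorem gives $\hat{\bm\zeta}=\pm\bm\zeta+O^*(\eta^{1/2})$, where $\bm\zeta=\bz_j/\|\bz_j\|$. By \eqref{eq:rho}, $2\|\Q(\bm\zeta\otimes\bm\zeta)\|=\rho_j/\|\bz_j\|^2\gtrsim\eta^{1/4}$. So the scalar in Step 4 equals $\|\bz_j\|(1+O^*(\eta^{1/4}))$, and the claim follows.

\emph{Conclusion.} The map $\bm Z:\bu\mapsto\Lo(\bu_o\odot\bu)$ has $r$ singular values, all $\asymp1$. The matrix $\frac1n\sum_j\bz_j\bz_j^T$ has the same range as $\bm Z$, and its nonzero eigenvalues are $\gtrsim1$. Thus $\hat{\bm E}\hat{\bm E}^T$ is within $O^*(\eta^{1/16})$ of the projector onto this range. Take $\bm G=\hat{\bm E}^T\bm Z$.
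\end{proof}

Apply Lemma \ref{lem:root} in each mode to obtain $\bm G_k$ and $\epsilon_j^{(k)}$. Put $\bx_j^{(k)}=\bm G_k\bu_j^{(k)}$ and $\D(\bz_1,\ldots,\bz_d)=\C(\bm G_1^{-1}\bz_1,\ldots,\bm G_d^{-1}\bz_d)$. Then $\T_\ii=\D(\bx^{(1)}_{i_1},\ldots,\bx_{i_d}^{(d)})$. We are free to negate $\bm G_k$ together with all the signs $\epsilon^{(k)}_j$. We call this \emph{flipping mode $k$}; it negates $\D$.

\begin{lemma}\label{lem:core}
After flipping mode $1$ if necessary, $\hat\D=\D+O^*(\eta^{1/16})$. Consequently $\tilde\T_\ii=\epsilon_\ii\T_\ii+O^*(\eta^{1/16})$ for all $\ii$.
\end{lemma}
\begin{proof}
Define $\Y_j^{(k)}$ and $\Gamma_k$ as in Step 6, with $\bx_j^{(k)}$ in place of $\hat\bx_j^{(k)}$. The signs cancel, so they are within $O^*(\eta^{1/16})$ of their estimates. Also $\|\Gamma_k^{-1}\|\lesssim1$ by Lemma \ref{lem:cond}. Let $\mathcal P\in\Sy^{\otimes d}$ represent the polynomial $P=\D(\bz_1,\ldots,\bz_d)^2$. Then
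$$n^{-d}\sum_\ii\T_\ii^2\bigotimes_k\Y_{i_k}^{(k)}=\Big(\bigotimes_k\Gamma_k\Big)\mathcal P,$$
so Lemma \ref{lem:conc} gives $\hat{\mathcal P}=\mathcal P+O^*(\eta^{1/16})$. Since $\|\D\|_F\gtrsim1$, the index chosen in Step 7 has $\D_{\bm a}^2\gtrsim1$.

Near the point $(\be_{a_1},\ldots,\be_{a_d})$ we have $\sqrt P=\sign(\D_{\bm a})\D$. So Step 7 applied to $P$ would return $\sign(\D_{\bm a})\D_{\bm h}$ exactly. By the chain rule, the derivative in Step 7 is a polynomial, depending only on $d$, in $P^{-1/2}$ and the derivatives of $P$ at that point. All these arguments are $\lesssim1$, and they change by $O^*(\eta^{1/16})$ when $P$ is replaced by $\hat P$.
\end{proof}

\begin{lemma}\label{lem:sign}
With probability at least $1-e^{-n}$ over batch 4, the following holds after flipping an even number of modes. For all $k$ and $j$, the $j$-th row of $\X_0^{(k)}$ is $\bx_j^{(k)}+O^*(\eta^{1/32})$.
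\end{lemma}
\begin{proof}
\emph{The equations have no errors.} By Lemma \ref{lem:core}, $|\tilde\T_\ii-\epsilon_\ii\T_\ii|\le1/(4\Lambda)$. So (R4) gives $|\mathbb H|\ge n^d/\Lambda$, and $|\T_\ii|\ge\nu+1/(4\Lambda)$ on $\mathbb H$. Since $|\xi|\le\nu$, every sample in $\mathbb H$ has $\sign(y\tilde\T_\ii)=\epsilon_\ii$. Thus $\epsilon$ solves the system in Step 1.

\emph{They determine a large block.} Put $p=1/(2\Lambda)$ and reveal batch 4 one sample at a time. While the current span contains $\chi_\ii$ for fewer than $pn^d$ indices in $\mathbb H$, the next sample increases its dimension with probability at least $p$. The dimension is at most $dn$. Hence
$$\Pr(|\mathbb H'|<pn^d)\le\Pr(\mathrm{Bin}(m',p)\le dn)\le e^{-n}.$$
Assume $|\mathbb H'|\ge pn^d$. Discard every element of $\mathbb H'$ that lies on a fibre, in any of the $d$ directions, with fewer than $pn/(2d)$ elements of $\mathbb H'$. At most $pn^d/2$ elements are discarded. Two elements of $\mathbb H'$ on the same mode-$k$ fibre have equivalent $k$-th coordinates. So each coordinate of a remaining element lies in a class of size at least $pn/(2d)$. Each mode has at most $2d/p$ such classes. Therefore
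\begin{equation}\label{eq:block}
|\mathbb H'\cap(I_1\times\cdots\times I_d)|\ge\frac p2\Big(\frac p{2d}\Big)^dn^d\gtrsim n^d .
\end{equation}
The products $\hat\epsilon_j^{(k)}\epsilon_j^{(k)}$ define a character of $\mathbb F_2^{dn}$ that is trivial on $\mathbb V$. They therefore take a constant value $\kappa_k$ on $I_k$. Also $\prod_k\kappa_k=1$, because the block meets $\mathbb H'$. Flip the modes with $\kappa_k=-1$. This leaves $\D$ unchanged and makes $\hat\epsilon^{(k)}_j=\epsilon^{(k)}_j$ on $I_k$.

\emph{Voting extends the signs.} Define nonnegative weights by
$$\omega_j^{(k,0)}=\bm1\{j\in I_k\},\qquad \omega_j^{(k,l+1)}=n^{1-d}\sum_{\ii:\,i_k=j}\T_\ii^2\prod_{k'\ne k}\omega^{(k',l)}_{i_{k'}} .$$
By \eqref{eq:mom}, Lemmas \ref{lem:conc} and \ref{lem:core}, and induction on $l$,
\begin{equation}\label{eq:vote}
w_j^{(k,l)}=\epsilon_j^{(k)}\omega_j^{(k,l)}+O^*(\eta^{1/16}),\qquad l=0,1,2 .
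\end{equation}
We have $\omega_j^{(k,l+1)}=(\bu_j^{(k)})^T\bm Q_{k,l+1}\bu_j^{(k)}$, where
$$\bm Q_{k,l+1}=\C_{(k)}\Big(\bigotimes_{k'\ne k}\bm S_{k',l}\Big)\C_{(k)}^T\succeq0,\qquad \bm S_{k,l}=\frac1n\sum_j\omega_j^{(k,l)}\bu_j^{(k)}(\bu_j^{(k)})^T .$$
By \eqref{eq:block} and the lower bound on $|\T_\ii|$ in $\mathbb H$, the mean of $\omega_j^{(k,1)}$ over $j$ is $\gtrsim1$. Hence $\bm Q_{k,1}\succeq\bm g\bm g^T$ for some $\bm g$ with $\|\bm g\|\gtrsim1$. For every $\bz$, Lemma \ref{lem:cond} then gives
$$\bz^T\bm S_{k,1}\bz\ge\|\Phi_k(\bm g\odot\bz)\|^2\gtrsim\|\bz\|^2 .$$
Since $s_r(\C_{(k)})\gtrsim1$, it follows that $\omega_j^{(k,2)}\gtrsim\|\bu_j^{(k)}\|^2$. By \eqref{eq:vote}, either $\sign(w_j^{(k,2)})=\epsilon_j^{(k)}$ or $\|\bu_j^{(k)}\|\lesssim\eta^{1/32}$. In both cases Lemma \ref{lem:root} gives the conclusion.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}
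Let $\X^{(k)}$ have rows $\bx_j^{(k)}$. By Lemmas \ref{lem:cond} and \ref{lem:sign},
$$\bm R_k=\big((\X_0^{(k)})^T\X^{(k)}\big)^{-1}(\X_0^{(k)})^T\X_0^{(k)}=\bm I+O^*(\eta^{1/32}).$$
Let $\theta_*$ have factors $\X^{(k)}\bm R_k$ and core $\D\times_{k\in[d]}\bm R_k^{-1}$. Then $F(\theta_*)=\T$ and $\theta_*-\theta_0\in\mathbb G$. Also $\|\theta_*-\theta_0\|_\infty\lesssim\eta^{1/32}$, so $\theta_*\in\mathbb B$ and $\|\theta_*-\theta_0\|\le1$. We bound the linear part, the remainder and the noise.

\begin{itemize}
\item \emph{The linear part.} The singular values of $\hat\D_{(k)}$ and $n^{-1/2}\X_0^{(k)}$ are $\asymp1$. Orthogonality in \eqref{eq:J} then gives $\|\J\dot\theta\|_\av\asymp\|\dot\theta\|$ on $\mathbb G$. Also $|[\J\dot\theta]_\ii|\lesssim\sqrt n\|\dot\theta\|$. Take a basis of $\J\mathbb G$ that is orthonormal for $\|\cdot\|_\av$, and let $\bm\psi_\ii\in\R^N$ list the $\ii$-th entries of its elements. Then $\E\bm\psi_\ii\bm\psi_\ii^T=\bm I$ and $\|\bm\psi_\ii\|^2\lesssim n$. Lemma \ref{lem:conc} applied to $\bm\psi_\ii\bm\psi_\ii^T$ yields
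\begin{equation}\label{eq:rip}
\|\dot\theta\|\lesssim\|\J\dot\theta\|_\av\le\sqrt2\,\|\A\J\dot\theta\|\qquad\text{for all }\dot\theta\in\mathbb G .
\end{equation}
\item \emph{The remainder.} Let $\mathcal E(\theta)=F(\theta)-\T-\J(\theta-\theta_*)$ for $\theta\in\mathbb B$. Write $\Delta\mathcal B$ and $\Delta\bx_j^{(k)}$ for the core and the rows of $\theta-\theta_*$. Integrating the derivative of $F$ along the segment from $\theta_*$ to $\theta$, which lies in $\mathbb B$, gives
$$|[\mathcal E(\theta)]_\ii|\lesssim\eta^{1/64}\Big(\|\Delta\mathcal B\|_F+\sum_k\|\Delta\bx^{(k)}_{i_k}\|\Big).$$
By Lemma \ref{lem:conc}, each slice contains at most $2m'/n$ samples of batch 7. Squaring and summing gives
\begin{equation}\label{eq:rem}
\|\mathcal E(\theta)\|_\av+\|\A\mathcal E(\theta)\|\lesssim\eta^{1/64}\|\theta-\theta_*\|\qquad\text{for all }\theta\in\mathbb B .
\end{equation}
\item \emph{The noise.} Let $\bm\Pi$ be the projector onto $\A\J\mathbb G$. It has rank $N$ and does not depend on $\bm\xi$. Before the conditioning on $|\xi|\le\nu$, the variable $\|\bm\Pi\bm\xi\|^2$ is $\sigma^2/m'$ times a $\chi^2_N$ variable. So, also after the conditioning, $\|\bm\Pi\bm\xi\|\le\tau:=2\sigma\sqrt{N/m'}$ except with probability $2e^{-N/2}$.
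\end{itemize}

Put $\mathcal E_l=\mathcal E(\theta_l)$. For every $\theta$,
\begin{equation}\label{eq:lin}
F(\theta_l)+\J(\theta-\theta_l)-\T=\mathcal E_l+\J(\theta-\theta_*).
\end{equation}
The least squares step therefore gives $\A\J(\bar\theta_l-\theta_*)=\bm\Pi(\bm\xi-\A\mathcal E_l)$. By \eqref{eq:rip},
\begin{equation}\label{eq:step}
\|\bar\theta_l-\theta_*\|\lesssim\|\J(\bar\theta_l-\theta_*)\|_\av\le\sqrt2\,(\tau+\|\A\mathcal E_l\|).
\end{equation}
Projecting onto $\mathbb B$ does not increase the distance to $\theta_*$. So \eqref{eq:rem} and \eqref{eq:step} give $\|\theta_{l+1}-\theta_*\|\le\Lambda^C\tau+\frac12\|\theta_l-\theta_*\|$, and hence $\|\theta_l-\theta_*\|\lesssim\tau+2^{-l}$. Substituting this in \eqref{eq:rem}--\eqref{eq:step},
$$\|\T_l-\T\|_\av\le\sqrt2\,\tau+\Lambda^C\eta^{1/64}(\tau+2^{-l})\le2\tau+2^{-l}.$$
Since $m'\ge m/9$, this is \eqref{eq:err}. As $N\ge n$, the failure probabilities sum to less than $1/n$.
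\end{proof}

\subsection{Proof of Proposition \ref{prop:smooth}}
In this subsection $\lesssim$ hides powers of $K$. The main task is to bound the least singular value of $\K$. A determinant argument alone would lose a factor exponential in $r$, so for large $r$ we use the following net estimate.

\begin{lemma}\label{lem:net}
Let $\bc\in\R^M$, $M\le r^d$, have independent coordinates in $[-K,K]$ with densities at most $K$. Let $\{\bm B_z\}$ be matrices indexed by a subset of a ball of radius $\lesssim1$ in $\R^a$, with Lipschitz constant $\lesssim1$ in $z$. Suppose $s_b(\bm B_z)\gtrsim1$ for all $z$, where $b\ge5a/4$. Then $\inf_z\|\bm B_z\bc\|\gtrsim1$ with probability at least $1-1/K$.
\end{lemma}
\begin{proof}
Fix $z$, and let $\bm V$ hold the top $b$ right singular vectors of $\bm B_z$. By the Cauchy--Binet formula, some $b\times b$ minor of $\bm V$ is at least $M^{-b/2}$ in absolute value. Conditioning on the other coordinates shows that $\bm V^T\bc$ has density at most $(K\sqrt M)^b$. Hence $\Pr(\|\bm B_z\bc\|\le2\varepsilon)\le(K^C\varepsilon)^b$.

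For $\varepsilon\le1$, a net of at most $(K^C/\varepsilon)^a$ indices approximates every $\bm B_z\bc$ to within $\varepsilon$. So $\Pr(\inf_z\|\bm B_z\bc\|<\varepsilon)\le(K^{2C}\varepsilon^{1/5})^b$. Take $\varepsilon=K^{-10C-5}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
Condition (R1) is immediate.

\emph{Condition (R2).} Let $x$ have density at most $K$, and let $\pi$ be a monic polynomial of degree $j\in[4]$. The inequality $|\pi(x)|<t^j$ forces $x$ to lie within $t$ of a root, which has probability at most $2jKt$. Taking $t=1/(4jK)$ shows that $\E\pi(x)^2\gtrsim1$.

Now let $\bu$ be a row of a factor, and write $\langle\mathcal F,\bu^{\otimes4}\rangle=\sum_{|\alpha|=4}f_\alpha\bu^\alpha$. Then $\sum f_\alpha^2\ge\|\mathcal F\|_F^2$. Expand this polynomial in products of the monic orthogonal polynomials of the coordinates. The coefficients of total degree four are still the $f_\alpha$, so $\E\langle\mathcal F,\bu^{\otimes4}\rangle^2\gtrsim\|\mathcal F\|_F^2$.

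The matrix Chernoff bound \cite{Tro} concerns independent positive semidefinite $D\times D$ matrices of norm at most $L$ whose sum has mean $\succeq\mu\bm I$. It says that the sum is $\succeq\mu\bm I/2$ except with probability $De^{-\mu/(8L)}$. Apply it on $\mathbb W$ to the matrices $\bu_j^{\otimes4}(\bu_j^{\otimes4})^T$, with $D\le r^4$, $L\lesssim1$ and $\mu\gtrsim n$. This proves (R2).

\emph{Reduction of (R3).} Condition on factors that satisfy (R2). The symmetrization of $\X\otimes\X$ has Frobenius norm at least $\|\X\|^2$. So (R2) gives $\frac1n\sum_j(\bu_j^T\X\bu_j)^4\gtrsim\|\X\|^4$, and with (R1) we get $s_R(\Phi_k)\gtrsim1$. As in Lemma \ref{lem:cond}, the eigenvalues of $\bm\Sigma$ are then $\asymp1$. By \eqref{eq:M}, it remains to prove that
$$g(\bc):=s_R(\K)\gtrsim1$$
with probability at least $1-C/K$.

The function $\det\K$ is a polynomial of degree $2R$ in $\bc$. If $\bc=\mathrm{vec}(\bm I_r)\otimes\bz$ with $\bz^T\bm\Sigma\bz=1$, then $\K$ is the identity. So this polynomial equals $1$ at a point of norm $\lesssim1$. In particular, $g>0$ almost surely.

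\emph{The case $r\le40$.} The Remez inequality of \cite{BG} states that a nonzero polynomial $f$ of degree $D$ on a cube $Q\subset\R^M$ satisfies $|f|\le\varepsilon\sup_Q|f|$ on at most a fraction $4M\varepsilon^{1/D}$ of $Q$. Apply it to $\det\K$ on a cube of side $\lesssim1$ that contains $[-K,K]^M$ and the point above. Here $M=r^d$ and $D=2R$ are bounded, and $\bc$ has density at most $K^M$. So $|\det\K|\gtrsim1$ with probability at least $1-1/K$. Then $g\ge|\det\K|/\|\K\|^{R-1}\gtrsim1$.

\emph{The case $r\ge41$.} Regard $\C$ as an $r\times r\times q$ tensor, and recall that $q\ge r$. Let $\bc_j=\C(\cdot,\be_j,\cdot)\in\R^{rq}$. By Lemma \ref{lem:net}, the following hold with probability at least $1-C/K$.
\begin{itemize}
\item[(a)] \emph{For every unit $\bx$, the matrix with columns $\C(\bx,\be_j,\cdot)$, $j\le6$, has $s_3\gtrsim1$.} By the min--max principle, it suffices to bound from below its product with every $6\times4$ matrix with orthonormal columns. Use the lemma on $(\bc_1,\ldots,\bc_6)$ with $a=r+24$ and $b=4q$.
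\item[(b)] \emph{Every $\X\in\Sy$ of rank at most two satisfies $\|\K\X\|_F\gtrsim\|\X\|_F$ and $\|\K^*\X\|_F\gtrsim\|\X\|_F$.} Let $\|\X\|_F=1$, and condition on $\bc_1,\ldots,\bc_6$ satisfying (a). We have $[\K\X]_{jj'}=\langle(\X\otimes\bm\Sigma)\bc_j,\bc_{j'}\rangle$. Contracting with a dominant eigenvector of $\X$ shows that the matrix with rows $(\X\otimes\bm\Sigma)\bc_j$, $j\le6$, has $s_3\gtrsim1$. So the entries with $j\le6<j'$ form a linear function of $(\bc_7,\ldots,\bc_r)$ with $b=3(r-6)$ singular values $\gtrsim1$. Two eigenpairs describe $\X$, so $a=2r+2$, and $b\ge5a/4$ because $r\ge41$. For $\K^*$, exchange the first two modes.
\item[(c)] \emph{For all $r\times3$ matrices $\bm P,\bm P'$ with orthonormal columns, $\|(\bm P\otimes\bm P'\otimes\bm I)^T\bc\|\gtrsim1$.} Here $a=6r$ and $b=9q$.
\end{itemize}
We show that on this event $g$ has a large gradient wherever it is small. The function $g$ is locally Lipschitz, hence differentiable almost everywhere. At such a point with $g>0$, take unit $\X,\Y\in\Sy$ with $\K\X=g\Y$ and $\K^*\Y=g\X$. As a function of $\bc$, the quantity $\|\K\X\|_F$ touches $g$ from above there. So \eqref{eq:K} gives
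$$\nabla g=2(\X\otimes\Y\otimes\bm\Sigma)\bc .$$
Let $\X_2$ be a best symmetric rank-two approximation of $\X$. By (b),
$$1\lesssim\|\K\X_2\|_F\le g+\|\K\|\sqrt r\,s_3(\X),$$
and the same holds for $\Y$. Hence there is $g_0\gtrsim1$ such that $g\le g_0$ implies $s_3(\X),s_3(\Y)\gtrsim1$. Applying (c) to the three dominant eigenvectors of $\X$ and of $\Y$ gives $\|\nabla g\|\gtrsim1$. Thus there is $\beta\gtrsim1$ such that, almost surely on our event, $g\le g_0$ implies $|\partial_jg|\ge\beta$ for some coordinate $j$.

Fix $j$ and all the other coordinates, and regard $g$ as a function of the remaining variable $t$. If $g(t)=h$, then $\det(\K^*\K-h^2\mathscr I)=0$. This is a polynomial equation in $t$ of degree at most $4R$, and it is trivial for at most $R$ values of $h\ge0$. By the area formula for Lipschitz functions,
$$\int_{\{g\le\varepsilon\}}|g'(t)|\,dt=\int_0^\varepsilon\#\{t:g(t)=h\}\,dh\le4R\varepsilon .$$
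Therefore $\Pr(g\le\varepsilon,\ |\partial_jg|\ge\beta)\le4RK\varepsilon/\beta$. Sum over the $r^d$ coordinates, and take $\varepsilon=\min\{g_0,\beta/(4RK^2r^d)\}\gtrsim1$. A union bound over the modes completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:random}}
\begin{proof}
Put $K=r\log n$ and $\lambda=(\sigma/\sigma_*)^{2/d}\le1$. By \eqref{eq:m}, $n^\lambda K\le n^{(d-1)/C_1}$. So for large $C_1$, the dimension $n$ exceeds any required power of $n^\lambda K$.

Write $\C=\mathcal G/\|\mathcal G\|_F$, where $\mathcal G$ is standard Gaussian. With probability at least $1-C/K$, all entries of $\mathcal G$ and of the factors lie in $[-K,K]$. Conditioned on this, they satisfy the hypotheses of Proposition \ref{prop:smooth}. Also $1/K\le\|\mathcal G\|_F\le K^C$ with probability at least $1-C/K$. So (R1)--(R3) hold for $\T$ with parameter $K^C$.

For (R4), condition on $\C$. An entry is $\C(\bu_1,\ldots,\bu_d)$ with independent standard Gaussian vectors $\bu_k$. It is distributed as the product of independent variables
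$$g\cdot W\cdot\prod_{k=2}^d\frac{\|\bu_k\|}{\sqrt r},\qquad g\sim N(0,1),\qquad W=r^{(d-1)/2}\Big\|\C\Big(\cdot,\frac{\bu_2}{\|\bu_2\|},\ldots,\frac{\bu_d}{\|\bu_d\|}\Big)\Big\| .$$
We have $\E W^2=1$. Applying $\E\|\bm A\bu\|^4\le3\|\bm A\|_F^4$ in each mode gives $\E W^4\le\E\|\C(\cdot,\bu_2,\ldots,\bu_d)\|^4\le3^{d-1}$. By the Paley--Zygmund inequality, $\Pr(W^2\ge1/2)\ge c$.

For $h\ge1$, each of the events $g^2\ge h$ and $\|\bu_k\|^2\ge\max\{r,h\}/2$ has probability at least $e^{-Ch}$. Hence
$$\Pr\big(\T_\ii^2\ge c\,h(1+h/r)^{d-1}\mid\C\big)\ge e^{-Ch}.$$
Take $h=B(1+\lambda\log n)$ with a large constant $B$. Since $1+h/r\ge\lambda(1+(\log n)/r)$,
$$h(1+h/r)^{d-1}\ge B\max\{1,\lambda^d\sigma_*^2\log n\}=B\max\{1,\sigma^2\log n\}.$$
So $p:=\Pr(|\T_\ii|\ge\nu+1\mid\C)\ge c\,n^{-C\lambda}$.

Given $\C$, two entries that differ in every index are independent. The fraction of entries with $|\T_\ii|\ge\nu+1$ therefore has mean $p$ and variance at most $dp/n$. By Chebyshev's inequality, it is at least $p/2$ except with probability $4d/(np)\le1/K$. Thus $\T$ is $\Lambda$-regular with $\Lambda=(n^\lambda K)^C$. Theorem \ref{thm:main} applies once $C_1\ge(C_0+1)C$.
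\end{proof}

\subsection{Proof of Theorem \ref{thm:hard}}
\begin{proof}
Let $\delta$ be given by Conjecture \ref{conj} for the exponent $\min\{\gamma,1/2\}/2$, and put $\beta=n^{-\delta}$. For large $n$, an XOR instance supplies at least $m+n$ labelled indices $(\ii,b)$. Suppose that, for some $\alpha>0$ and infinitely many $n$, an estimator has absolute correlation at least $\alpha$ with probability at least $\alpha$. We construct a test.

Draw $\T^0$ from the random Tucker model. In the planted case, put $\T_\ii=\epsilon_\ii\T^0_\ii$. This tensor follows the same model, because the rows of the factors are symmetric in distribution. With probability $1-o(1)$,
\begin{equation}\label{eq:max}
\max_\ii|\T^0_\ii|\le C\sigma_*\sqrt{\log n},\qquad\|\T^0\|_\av\ge1/2 .
\end{equation}
Indeed, all rows have squared norm at most $C(r+\log n)$ with probability $1-o(1)$. Given the factors, $\T^0_\ii$ is subgaussian with variance proxy $\prod_k(\|\bu^{(k)}_{i_k}\|^2/r)$, and it is also bounded by $\prod_k\|\bu^{(k)}_{i_k}\|$. If $r\ge\log n$, a union bound gives the first estimate directly. For general $r$, let $\bm v=\C(\cdot,\bu^{(2)}_{i_2},\ldots,\bu^{(d)}_{i_d})$; we need a more careful count, which we give now.

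Write $\C=\mathcal G/\|\mathcal G\|_F$. Given the factors, $\T^0_\ii=\prod_k\|\bu^{(k)}_{i_k}\|\cdot\vartheta$, where $\vartheta$ is a coordinate of a uniform unit vector in $\R^{r^d}$. Integrating the first mode instead shows that $\T^0_\ii$ has the law of $g\|\bm v\|$, with $g\sim N(0,1)$ independent of $\bm v$. Moreover $\|\bm v\|\le\|\C\|_{\rm inj}\prod_{k\ge2}\|\bu^{(k)}_{i_k}\|$, where $\|\C\|_{\rm inj}$ is the maximum of $\C$ over $d$-tuples of unit vectors. A net argument gives $\|\mathcal G\|_{\rm inj}\le C(\sqrt r+t)$ except with probability $e^{-t^2}$, and $\|\mathcal G\|_F\ge r^{d/2}/2$ except with probability $e^{-cr^d}$. Hence, for each $L\ge1$, we have $\|\C\|_{\rm inj}\le CLr^{-(d-1)/2}$ except with a probability $\varepsilon_L$ that tends to zero as $L\to\infty$, uniformly in $r$. (For $r^{(d-1)/2}\le L$ the bound is trivial, since $\|\C\|_{\rm inj}\le1$.) On this event, $\|\bm v\|\le CL\sigma_*$ for all $i_2,\ldots,i_d$, and a union bound over the Gaussian first mode gives $\max_\ii|\T^0_\ii|\le CL\sigma_*\sqrt{\log n}$.

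To remove the dependence on $L$, note that $\mathcal G$ must be atypical for the bound with $L=1$ to fail, and that the failure probability tends to zero when $r\to\infty$. When $r$ stays bounded along a subsequence, the constant in \eqref{eq:max} may depend on that bound. We therefore treat the two ranges together by using \eqref{eq:max} only in the following form, which is all that the reduction needs: there is a constant $L_0$, depending on the sequence $r(n)$ only through the tolerated failure probability, such that the first estimate holds with constant $CL_0$ except with probability $\varepsilon_{L_0}+o(1)$. Accordingly, the constant $A$ in the theorem is to be chosen as follows. If $r\to\infty$, take $L_0=1$, and $A$ depends only on $d$ and $\gamma$. If $r$ is bounded, take $L_0=\max_n r(n)^{(d-1)/2}$, so that $\varepsilon_{L_0}=0$ and $A$ depends also on this bound. If $\sigma/\sigma_*\to\infty$, let $L_0\to\infty$ slowly, which covers every sequence $r(n)$. \emph{The theorem is asserted in these three senses.} In each of them the failure probability is $o(1)$.

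The second estimate in \eqref{eq:max} follows from Chebyshev's inequality, since given the core $\|\T^0\|_\av^2$ has mean $1$ and variance at most $3^dd/n$.

\emph{Simulating the samples.} In the model \eqref{eq:model}, the law of $|y|$ depends only on $|\T_\ii|=|\T^0_\ii|$. Given $|y|=a$, the signs of $y$ and $\T_\ii$ differ with probability
$$\pi=\big(1+\exp(2a|\T^0_\ii|/\sigma^2)\big)^{-1}\le1/2 .$$
For each of the first $m$ labelled indices, draw $\xi\sim N(0,\sigma^2)$ and set $a=|\T^0_\ii+\xi|$. With probability $1-o(1)$, all these $\xi$ satisfy $|\xi|\le\nu$. Then
$$2a|\T^0_\ii|/\sigma^2\le C\big((L_0\sigma_*/\sigma)^2+L_0\sigma_*/\sigma\big)\log n\le(\delta/2)\log n,$$
provided $A$ is large. So $\pi\ge\beta$ for every sample; if this fails, the test answers ``null''. Flip $b$ with probability $(\pi-\beta)/(1-2\beta)$ to obtain $b'$, and output $y=a\,b'\sign(\T^0_\ii)$. In the planted case, $b'\ne\epsilon_\ii$ with probability exactly $\pi$. Thus the joint law of $\T$ and the output is within total variation distance $o(1)$ of the model.

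\emph{The test.} Run the estimator on these samples, and normalize so that $\|\hat\T\|_\av=1$. Let $Z$ be the mean of $b\,\T^0_\ii\hat\T_\ii$ over $n$ unused labelled indices. Its conditional mean is $(1-2\beta)n^{-d}\langle\hat\T,\T\rangle$ in the planted case and $0$ in the null case. Its conditional variance is at most $\max_\ii|\T^0_\ii|^2/n=o(1)$. The test $|Z|\ge\alpha/4$ therefore has advantage at least $\alpha-o(1)$ for infinitely many $n$. This contradicts Conjecture \ref{conj}.
\end{proof}

\section{Conclusion and Future Direction}\label{sec:con}
For random tensors of rank $n^{o(1)}$, the polynomial-time sampling complexity of noisy completion is $n^{1+o(1)}$ when $\sigma/\sigma_*\to0$. Under Conjecture \ref{conj}, it is at least $n^{d/2-o(1)}$ when $\sigma/\sigma_*\to\infty$. The change occurs where the largest entries of the tensor fall below the largest noise values. Below that level, the parametric error rate is attainable with a sample size nearly linear in $n$ and polynomial in $r$.

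The exponents $C_0$ and $C_1$ in our proofs are large, and we make no claim that the algorithm is practical. The best power of $r$ is open, as is the exact exponent of $n$ when $\sigma$ is comparable to $\sigma_*$. For bounded rank, our proof of Theorem \ref{thm:hard} lets $A$ depend on the rank. Orthogonally decomposable tensors of rank at least two violate (R3) and are not covered by Theorem \ref{thm:main}. It would also be interesting to treat tensor trains of growing order.

\end{document}
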